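\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Smooth entire minimizers]{On the failure of the Liouville theorem for minimizing harmonic maps into the 2-sphere in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
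In dimensions three and four the singularities of minimizing harmonic maps into $\Sp^2$ are topologically nontrivial, and smooth entire minimizers are constant. For every sufficiently large $n$ we construct:
\begin{enumerate}
\item a smooth nonconstant map $u\colon\R^n\to\Sp^2$ that minimizes the Dirichlet energy on every bounded domain;
\item a minimizing tangent map $\R^n\to\Sp^2$ with an isolated singularity, which disappears under arbitrarily small smooth perturbations of the boundary data.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A map $u\in W^{1,2}_{loc}(\R^n,\Sp^k)$ is an \emph{entire minimizer} if on every bounded domain $\Omega\subset\R^n$ it minimizes
\[
\int_\Omega|\nabla v|^2\quad\text{among $v\in W^{1,2}(\Omega,\Sp^k)$ with $v-u\in W^{1,2}_0(\Omega)$.}
\]
The Liouville problem asks whether a \emph{smooth} entire minimizer has to be constant. It is the blown-up form of two local questions: whether smooth minimizers obey an interior gradient estimate, and whether every singularity survives a perturbation of the boundary data.

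Schoen and Uhlenbeck \cite{SU84} obtained Liouville theorems in low dimensions by excluding nonconstant tangent maps. For $k\ge3$ the range in which these can be excluded was enlarged by Lin and Wang \cite{LW06}, and recently by Li \cite{Li26a} to the optimal one, $n\le\min\{k,6\}$. In all dimensions, Solomon \cite{Sol85} proved that an entire minimizer is constant if its image stays away from a totally geodesic subsphere of codimension two. On the other hand, the Liouville theorem fails if $n,k\ge7$. The reason is that the equator map $\R^7\to\Sp^7$ is minimizing \cite{JK83,SU84}, and its singularity can be removed by pushing the boundary data into an open hemisphere. See \cite{MS90}, and \cite{Li26b} for recent results on generic boundary data.

The target $\Sp^2$ has so far behaved differently. Singular tangent maps exist from dimension three on, but they carry topological charge.

\begin{theorem}[{\cite{BCL86}, \cite[Theorem 1.2]{GGZ26}}]\label{th:known}
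Let $\Phi\colon\R^n\to\Sp^2$ be a nonconstant $0$-homogeneous minimizer which is smooth away from the origin. Up to isometries, $\Phi$ is $x/|x|$ if $n=3$, and the cone over the Hopf fibration if $n=4$.
\end{theorem}

The Hopf cone is indeed minimizing, by \cite{CG89}. In dimension three, the nonzero degree of $x/|x|$ is behind the theorem of Almgren and Lieb \cite{AL88} that singular points of a limit of minimizers are limits of singular points, and behind the stability theorem of Hardt and Lin \cite{HL89}. Theorem~\ref{th:known} also settles the Liouville problem for $n\le4$. A nonconstant entire minimizer has bounded rescaled energy \cite{HKL88}, and hence a nonconstant homogeneous blow-down. The blow-down has nonzero degree on some $2$-sphere, or nonzero Hopf invariant on $\Sp^3$, and so it is not a limit of smooth minimizers.

To our knowledge the problem for $\Sp^2$ has been open in every dimension $n\ge5$. We show that in high dimensions the answer is negative.

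\begin{theorem}\label{th:main}
There is $n_0$ such that for every $n\ge n_0$ there exists a nonconstant entire minimizer $u\in C^\infty(\R^n,\Sp^2)$.

Moreover, as $R\to\infty$ the maps $u(R\,\cdot)$ converge in $W^{1,2}_{loc}(\R^n)$ and in $C^\infty_{loc}(\R^n\setminus\{0\})$ to a $0$-homogeneous entire minimizer $\Phi$ with $\sing\Phi=\{0\}$. On every bounded domain, $u$ and $\Phi$ are the only minimizers with their respective boundary values.
\end{theorem}

In particular, the three-dimensional stability theory has no analogue for general singular points.

\begin{corollary}[An unstable singularity]\label{co:main}
Let $n\ge n_0$. There are maps $\varphi_j\to\varphi$ in $C^\infty(\Sp^{n-1},\Sp^2)$, each with a unique minimizing extension to the unit ball, such that the extension of $\varphi$ is singular exactly at the origin, while the extensions $u_j$ of $\varphi_j$ are smooth. In addition, $\sup_{B_{1/2}}|\nabla u_j|\to\infty$.
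\end{corollary}

The maps in Theorem~\ref{th:main} remain minimizing when $\Sp^2$ is viewed as an equatorial subsphere of $\Sp^k$. Thus in high dimensions the Liouville theorem fails for every $k\ge2$, including $3\le k\le 6$. It holds for $k=1$, so $\Sp^2$ is the smallest sphere for which such examples exist. The pair $(\Phi,u)$ resembles the Simons cone together with a leaf of its foliation \cite{BDG69,HS85}. Our proof gives no numerical value of $n_0$, and the first dimension in which the Liouville theorem fails remains unknown.

The proof starts from the observation that the Laplacian in a large number $N$ of variables acts on radial functions like a time derivative. This idea was used by Perelman \cite[Section 6]{Per02}, and Davey \cite{Dav18} used it to derive parabolic theorems, also for harmonic maps, from elliptic ones. We use it to construct solutions of the elliptic problem. The gain is that Hardy's inequality improves with $N$. By the argument of J\"ager and Kaul \cite{JK83}, harmonic maps with gradient bounds independent of $N$ are then minimizing for large $N$. The main ingredient is the existence of homogeneous maps with such bounds.

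\begin{theorem}\label{th:cones}
There are constants $\Lambda$ and $N_0$ such that for every $N\ge N_0$ there is a nonconstant $0$-homogeneous harmonic map $\Phi_N\in C^\infty((\R^3\times\R^N)\setminus\{0\},\Sp^2)$, depending only on $x\in\R^3$ and $t=|y|^2/(2N)$, $y\in\R^N$, with
\begin{equation}\label{eq:conebound}
|\nabla\Phi_N|^2\le\frac{\Lambda}{t+|x|^2}.
\end{equation}
\end{theorem}

We prove this in Section~\ref{s:cones}. In Section~\ref{s:smooth} we remove the singularity by a shift in $t$, followed by a small correction.

\textbf{Notation.}
From now on $n=N+3$, points of $\R^n$ are written as $(x,y)\in\R^3\times\R^N$, and $t=|y|^2/(2N)$. Apart from competitors in the minimization problem, all functions depend only on $(x,t)$. The symbols $\nabla$ and $\Delta$ refer to $\R^n$, so that
\begin{equation}\label{eq:laplace}
\Delta f=\Delta_xf+f_t+\frac{2t}{N}f_{tt},\qquad|\nabla f|^2=|\nabla_xf|^2+\frac{2t}{N}|f_t|^2.
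\end{equation}
The tension field of a map into $\Sp^2$ is $\tau(u)=\Delta u+|\nabla u|^2u$. For $v\in\R^3$ we write $v^\flat=(v_1,v_2,0)$. The positive constants $c$ and $C$ never depend on $N$.

\section{Estimates independent of the dimension}

\subsection{A criterion for minimality}

\begin{lemma}[{cf.\ \cite{JK83}}]\label{la:hardy}
Let $N\ge3$ and let $u\in W^{1,2}_{loc}(\R^n,\Sp^k)$ be weakly harmonic, with $|\nabla u|^2\le A/t$ and $8NA<(N-2)^2$. Then on every bounded domain $u$ is the unique minimizer with its boundary values.
\end{lemma}

\begin{proof}
Let $u+\phi$ be a competitor, so that $2u\cdot\phi=-|\phi|^2$. We test the equation with $\phi$ and apply Hardy's inequality in $y$:
\[
\int|\nabla(u+\phi)|^2-|\nabla u|^2=\int|\nabla\phi|^2-|\nabla u|^2|\phi|^2\ge\Big(\frac{(N-2)^2}{4}-2NA\Big)\int\frac{|\phi|^2}{|y|^2}.\qedhere
\]
\end{proof}

\subsection{The Poisson equation}

The constants in the usual elliptic estimates grow with $n$. We avoid them by using the heat semigroup $e^{s\Delta}$ of $\R^n$.

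\begin{lemma}\label{la:poisson}
Let either $\varrho\in\{t,1+t\}$ and $\nu\ge0$, or $\varrho=t+|x|^2/20$ and $\nu=0$. Let $N\ge8\nu+12$. Suppose that $|\psi|\le A\varrho^{-\nu}$ and $|\Delta\psi|\le B\varrho^{-\nu-1}$ in $\{\varrho>0\}$. Then for all $s,\kappa>0$
\begin{align}
|\nabla\psi|&\le(2s)^{-1/2}\big(e^{s\Delta}|\psi|^2\big)^{1/2}+(2s)^{1/2}B\varrho^{-\nu-1},\label{eq:grad1}\\
|\nabla\psi|&\le(\kappa^{-1}A+\kappa B)\varrho^{-\nu-1/2}.\label{eq:grad2}
\end{align}
If $\nu>0$, then $|\psi|\le\frac2\nu B\varrho^{-\nu}$, and every $g$ with $|g|\le B\varrho^{-\nu-1}$ is the Laplacian of exactly one such $\psi$.
\end{lemma}

\begin{proof}
For $0\le b\le2\nu+2$ we have
\[
\Delta\varrho^{-b}=-b\varrho^{-b-1}\Big(\Delta\varrho-(b+1)\frac{|\nabla\varrho|^2}{\varrho}\Big)\le-\frac b2\varrho^{-b-1}.
\]
Indeed, $\Delta\varrho\ge1$, while $|\nabla\varrho|^2\le2\varrho/N$ for the first two weights and $|\nabla\varrho|^2\le\varrho/5$ for the third. Since $2b+2<N$, a cutoff argument shows that the set $\{\varrho=0\}$ contributes nothing to the distributional Laplacians of $\varrho^{-b}$ and $\psi$. It follows that
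\[
e^{s\Delta}\varrho^{-b}\le\varrho^{-b},\qquad b\int_0^\infty e^{s\Delta}\varrho^{-b-1}\,ds\le2\varrho^{-b},\qquad\psi=e^{s\Delta}\psi-\int_0^se^{s'\Delta}\Delta\psi\,ds'.
\]
The coordinate functions are orthonormal for the standard Gaussian measure. Differentiating the heat kernel and using Bessel's inequality, we therefore get $|\nabla e^{s\Delta}g|^2\le(2s)^{-1}e^{s\Delta}|g|^2$. Applied to the formula for $\psi$, this gives \eqref{eq:grad1}. The choice $2s=\kappa^2\varrho$ at the given point yields \eqref{eq:grad2}.

If $\nu>0$, then $e^{s\Delta}\varrho^{-\nu}\to0$ as $s\to\infty$, so that $\psi=-\int_0^\infty e^{s\Delta}\Delta\psi\,ds$. The same integral, with $g$ in place of $\Delta\psi$, solves $\Delta\psi=g$. The remaining claims follow.
\end{proof}

To control derivatives in $t$ we use the identity $(t^{N/2}f_t)_t=\frac N2t^{N/2-1}\Delta_yf$. If $t^{N/2}f_t\to0$ as $t\to0$, it gives
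\begin{equation}\label{eq:average}
f_t(x,t)=\frac N2\int_0^1s^{N/2-1}(\Delta_yf)(x,st)\,ds.
\end{equation}
In particular, $|\Delta_yf|\le t^{-\nu}$ implies $|f_t|\le2t^{-\nu}$ if $N\ge4\nu$.

\section{Homogeneous maps with an isolated singularity}\label{s:cones}

\subsection{Outline}

We look for maps that rotate $p$ times around the vertical axis of $\Sp^2$ when $x$ rotates once around the $x_3$-axis. This reduces the problem to a weighted harmonic map equation in a half-plane, with a potential of size $\eps^{-2}\sim p^2$. Near the maximum of the weight we place a harmonic sphere of size $\lambda$ at a point $a=a_1+ia_2$, and its mirror image at $\bar a$. Heuristically, the energy of each of the two is
\[
8\pi\Big(1-\frac{a_1^2}{2}-\frac{a_2^2}{4}-\frac{\lambda^2}{2a_2^2}+\frac{\lambda^2}{\eps^2}\log\frac1\eps\Big),
\]
and this function has a nondegenerate critical point. The weight pushes the spheres apart and the potential shrinks them, while their mutual attraction opposes both effects.

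The proof does not use this expansion. It is a Lyapunov--Schmidt reduction, in which the finite-dimensional equations are computed from Pohozaev identities. This general scheme is standard. For the gluing of concentrated harmonic spheres in the heat flow, at points and along a circle, see \cite{DPW20,DPPW19}.

Throughout this section $p$ is a large integer, $N\ge p^4$, and
\[
\eps=\sqrt2/p,\qquad L=\log(1/\eps),\qquad h=\eps/\sqrt L.
\]
The parameters are
\[
a=h(\alpha_1+i\alpha_2),\qquad\lambda=\beta h^2,\qquad\sigma=(\alpha_1,\alpha_2,\beta)\in\Sigma:=[-1,1]\times[\tfrac12,1]\times[\tfrac14,\tfrac12].
\]
Constants do not depend on $p$, $N$, $\sigma$, and $o(1)$ refers to $p\to\infty$, uniformly in $N$ and $\sigma$.

\subsection{Equivariant maps}

Let $R_\theta$ be the rotation of $\R^3$ by the angle $\theta$ around $e_3$. We call a map $u\colon\R^n\setminus\{0\}\to\R^3$ \emph{equivariant} if it is even in $x_3$ and $u(R_\theta x,t)=R_{p\theta}u(x,t)$. A homogeneous equivariant map is determined by its \emph{profile}
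\[
\xi=\xi_1+i\xi_2\longmapsto u\big((r,0,\xi_2),1\big),\qquad r:=\sqrt2+\xi_1>0,
\]
which we denote by the same letter. We write $D=(\partial_1,\partial_2)$ for the gradient in $\xi$, and use the subscripts $\xi$, $\bar\xi$ for complex derivatives. If $u$ is $0$-homogeneous, then $2tu_t=-x\cdot\nabla_xu$. In terms of profiles, \eqref{eq:laplace} becomes
\begin{equation}\label{eq:reduced}
|\nabla u|^2=g^{ij}\partial_iu\cdot\partial_ju+V|u^\flat|^2,\qquad\Delta u=\frac1w\partial_i(wg^{ij}\partial_ju)-Vu^\flat.
\end{equation}
Here, with $z=(r,\xi_2)$,
\[
g^{ij}=\delta_{ij}+\frac{z_iz_j}{2N},\qquad V=\frac{p^2}{r^2},\qquad w=c_N\,r\Big(1+\frac{|z|^2}{2N}\Big)^{-\frac{N+1}{2}},
\]
and $c_N$ is chosen so that $w=1$ at $\xi=0$. For $|\xi|\le1$ we have $g^{ij}-\delta_{ij}=O(1/N)$ in $C^1$, and
\begin{equation}\label{eq:weight}
Dw=-(\xi_1,\tfrac12\xi_2)+O(|\xi|^2+1/N),\qquad V=\eps^{-2}(1+O(|\xi|)).
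\end{equation}
Put $d\mu=w\,d\xi$. For an invariant function $f$ which is homogeneous of degree $-2$, the integral $\int f\,d\mu$ is a fixed multiple of $\int_{\Sp^{n-1}}f$. We solve all equations on the closed manifold $\Sp^{n-1}$, so no boundary conditions arise at $r=0$ or $\xi=\infty$.

\subsection{The approximate solution}

Let $\Pi(\zeta)=(2\zeta,1-|\zeta|^2)/(1+|\zeta|^2)$ be the inverse stereographic projection. The harmonic sphere of size $\lambda$ centered at $a$ is
\[
b(\xi)=\Pi\Big(\frac{\lambda}{\xi-a}\Big).
\]
Let $K_0,K_1$ be the modified Bessel functions, and $k(s)=sK_1(s)$. Recall that $k(0)=1$ and $k'(s)=-sK_0(s)$, that $K_0(s)=O(|\log s|)$ near $0$, and that $K_0$, $K_1$ and their derivatives are $O(e^{-s})$ at infinity. Away from $0$, the function $G(\xi)=k(|\xi|/\eps)/\xi$ satisfies
\[
4G_{\xi\bar\xi}=\eps^{-2}G,\qquad G_{\bar\xi}=-\tfrac12\eps^{-2}K_0(|\xi|/\eps).
\]
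Fix a radial cutoff function $\chi_0\ge0$, compactly supported in the unit disc and equal to $1$ for $|\xi|\le\frac12$. Let $u_0$ be the $0$-homogeneous equivariant map with profile
\[
u_0=\Pi(\zeta),\qquad\zeta(\xi)=\lambda\chi_0(\xi)\big(G(\xi-a)+G(\bar\xi-a)\big).
\]
It equals $e_3$ near $\{x_1=x_2=0\}$ and near $\{y=0\}$. We also set
\[
s=\operatorname{dist}(\xi,\{a,\bar a\}),\qquad E=e^{-s/(2\eps)},\qquad\rho=\min\{\lambda+s,\eps\}\sqrt{t+|x|^2/20}.
\]
We regard $s$ and $E$ as $0$-homogeneous functions on $\R^n$, so that $\rho$ is $1$-homogeneous. For $|\xi|\le1$ the profile of $\rho$ is comparable to $\min\{\lambda+s,\eps\}$. Finally, let $\Omega=\{|\xi|<4\eps,\ \xi_2>0\}$.

\begin{lemma}\label{la:ansatz}
The map $u_0$ is $C^{1,1}$ on $\Sp^{n-1}$, and
\begin{align}
|u_0^\flat|+\rho|\nabla u_0|+\rho^2|D^2u_0|&\le\frac{C\lambda E}{\lambda+s},\label{eq:u0}\\
|u_0-b|+\rho|D(u_0-b)|&\le Ch\quad\text{in }\Omega,\label{eq:u0b}\\
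\rho^2|\tau(u_0)|&\le C\eps^2E^{1/2}.\label{eq:error}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $|\xi|\le1$ and $\xi_2\ge0$. Then $s=|\xi-a|$ and $|\bar\xi-a|\ge\max\{s,a_2\}$, so that
\begin{equation}\label{eq:zeta}
\begin{gathered}
|\zeta|+s|D\zeta|+s^2|D^2\zeta|\le\frac{C\lambda E}{s},\qquad1+|\zeta|^2\ge c\,\frac{(\lambda+s)^2}{s^2},\\
|\zeta_{\bar\xi}|\le C\Big(1+\log_+\frac\lambda s\Big)E.
\end{gathered}
\end{equation}
In the last estimate we used $\lambda/a_2^2\le C$, $\lambda/\eps^2\le1/L$ and $\log(\eps/\lambda)\le CL$. This proves \eqref{eq:u0} for $s\ge\lambda$. For $s\le\lambda$ we use the coordinate
\[
\frac1\zeta=\frac{\xi-a}{\lambda\big(k(s/\eps)+(\xi-a)G(\bar\xi-a)\big)},
\]
whose derivatives of order $j\le2$ are $O(\lambda^{-j})$.

In $\Omega$ the function $\zeta_1=\zeta-\lambda/(\xi-a)$ satisfies $|\zeta_1|+s|D\zeta_1|\le C\lambda/a_2\le Ch$. The derivatives of $\Pi$ of order $j=1,2$ are $O((1+|\zeta|)^{-j-1})$, and \eqref{eq:u0b} follows by the chain rule.

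For $|\xi|\ge\frac12$, \eqref{eq:error} follows from \eqref{eq:u0}, since $\lambda\le\eps^2$. Let $|\xi|\le\frac12$. By \eqref{eq:weight} and \eqref{eq:u0}, replacing $g^{ij}$ with $\delta_{ij}$ and $w$ with $1$ in \eqref{eq:reduced} changes $\tau(u_0)$ by at most $C(\lambda+1/N)\rho^{-2}E$. The resulting vector has length
\[
\frac{2}{1+|\zeta|^2}\Big|(\eps^{-2}-V)\zeta+\frac{2V|\zeta|^2\zeta}{1+|\zeta|^2}-\frac{8\bar\zeta\,\zeta_\xi\zeta_{\bar\xi}}{1+|\zeta|^2}\Big|.
\]
By \eqref{eq:zeta}, the contributions of the three terms are bounded by constant multiples of
\[
\frac{\eps+s}{\eps^2}\,\frac{\lambda E}{\lambda+s},\qquad\frac{\lambda^2E}{\eps^2(\lambda+s)^2},\qquad\frac{\lambda^2sE}{(\lambda+s)^4}\Big(1+\log_+\frac\lambda s\Big).
\]
Each of these is at most $C\lambda\rho^{-2}E^{1/2}$.
\end{proof}

\subsection{The linearized problem}

By a \emph{field} we mean an equivariant map that is pointwise orthogonal to $u_0$. Let $P_0$ be the orthogonal projection onto $u_0^\perp$. For fields $v$ and $f$, homogeneous of degree $0$ and $-2$ respectively, we put $[v]=|v|+\rho|\nabla v|$ and
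\begin{gather*}
\|v\|_H^2=\int\rho^{-2}[v]^2\,d\mu,\qquad\|v\|_*=\sup\,[v]+\|v\|_H,\\
\|f\|_{**}=\sup\rho^2|f|+\Big(\int\rho^2|f|^2\,d\mu\Big)^{1/2}.
\end{gather*}
Since $\int_{|\xi|\le1}\rho^{-2}E\,d\xi\le CL$, estimate \eqref{eq:error} gives
\begin{equation}\label{eq:errornorm}
\|\tau(u_0)\|_{**}\le C\eps^2L.
\end{equation}
The Jacobi operator and its quadratic form are
\[
\cJ v=P_0\Delta v+|\nabla u_0|^2v,\qquad Q(v)=\int|\nabla v|^2-|\nabla u_0|^2|v|^2\,d\mu.
\]

We compare $Q$ with the forms $q_A(v)=\int_A|Dv|^2-|Db|^2|v|^2\,d\xi$, where $A$ is a subset of the plane and $v\perp b$. The map $b$ identifies the extended plane conformally with $\Sp^2$, and $q_{\mathbb C}$ then becomes the second variation at the identity map of $\Sp^2$. It is classical that this form is nonnegative, and that its kernel $\cK$ is the six-dimensional space of conformal vector fields. The elements of $\cK$ that vanish at $\xi=\infty$ are spanned by
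\[
Z_1=\lambda\partial_1b,\qquad Z_2=\lambda\partial_2b,\qquad Z_3=(\xi-a)\cdot Db,\qquad Z_4=e_3\times b.
\]
The two remaining directions will be controlled by the potential. Let $\omega=\lambda^{-2}\chi_0((\xi-a)/\lambda)$, and let $F_j$ be the field of degree $-2$ whose profile for $\xi_2>0$ is $\omega P_0Z_j/w$. We impose the conditions
\begin{equation}\label{eq:orth}
\int v\cdot F_j\,d\mu=0,\qquad j=1,\dots,4.
\end{equation}

\begin{lemma}[Coercivity]\label{la:coercive}
For large $p$, every $0$-homogeneous field $v\in W^{1,2}(\Sp^{n-1})$ with \eqref{eq:orth} satisfies $Q(v)\ge cL^{-3}\|v\|_H^2$.
\end{lemma}

\begin{proof}
\textsc{Step 1 (reduction to $\Omega$).}
Since $v\perp u_0$, we have $|v_3|\le|u_0^\flat||v|$. Moreover,
\begin{equation}\label{eq:outer}
\rho=\eps\sqrt{t+|x|^2/20},\qquad V\ge\frac{1}{10\rho^2},\qquad|u_0^\flat|+\rho|\nabla u_0|\le C\eps\qquad\text{for }|\xi|\ge2\eps.
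\end{equation}
By \eqref{eq:reduced}, in this region the integrand of $Q$ is at least $c\rho^{-2}[v]^2$. By symmetry it remains to show that the contribution of $\Omega$ to $Q(v)$ is at least $cL^{-3}M$, where
\[
M=\int_\Omega|Dv|^2+\rho^{-2}|v|^2\,d\xi.
\]
Let $\tilde v=v-(v\cdot b)b$. By \eqref{eq:u0b}, $|\tilde v-v|+\rho|D(\tilde v-v)|\le Ch(|v|+\rho|Dv|)$. In $\Omega$ we also have $V\le C\rho^{-2}$ and $V|u_0^\flat|^2\le C\eps^2\rho^{-2}$. Hence the contribution of $\Omega$ is at least $I-C\eps M$, where
\[
I=q_\Omega(\tilde v)+\eps^{-2}\int_\Omega|\tilde v|^2\,d\xi.
\]
Condition \eqref{eq:orth} says that $\int\omega\,\tilde v\cdot Z_j\,d\xi=0$.

\textsc{Step 2 (the complement of the kernel).}
Let $B=\{|\xi-a|<a_2\}\subset\Omega$ and $\|f\|_B^2=\int_B|Df|^2+|Db|^2|f|^2\,d\xi$. On $\Sp^2$, the disc $B$ is the complement of a cap of radius $O(h)$. Inversion in $\partial B$, followed by projection onto $b^\perp$, extends any $f\perp b$ from $B$ to a vector field on $\Sp^2$ of $W^{1,2}$-norm at most $C\|f\|_B$.

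On $B$ write $\tilde v=Z+v^\perp$, where $Z\in\cK$ and $v^\perp$ is orthogonal to $\cK$ in $L^2(B,|Db|^2d\xi)$. For large $p$ we have $q_B(v^\perp)\ge c\|v^\perp\|_B^2$. Otherwise a sequence of normalized extensions would converge, weakly in $W^{1,2}(\Sp^2)$ and strongly in $L^2$, to a nonzero vector field orthogonal to $\cK$ with $q_{\mathbb C}\le0$.

Let $\|Z\|$ be the norm in $W^{1,2}(\Sp^2)$. Since $Z$ is in the kernel of $q_{\mathbb C}$, for $f$ extended as above we have $|q_B(Z,f)|=|q_{\mathbb C\setminus B}(Z,f)|\le Ch\|Z\|\|f\|_B$. Also $\|Z\|^2+\|v^\perp\|_B^2\le CM$, and $|Db|\le Ch/\rho$ in $\Omega\setminus B$. Altogether,
\begin{equation}\label{eq:J}
J:=\|v^\perp\|_B^2+\int_{\Omega\setminus B}|D\tilde v|^2\,d\xi+\eps^{-2}\int_\Omega|\tilde v|^2\,d\xi\le C(I+C\eps M).
\end{equation}

\textsc{Step 3 (the kernel).}
Integrating along rays that start in $\{\lambda/2<s<\lambda\}$, we see that for any $f$
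\begin{equation}\label{eq:circle}
\frac1\ell\int_{\{|\xi-a|=\ell\}}|f|^2\le CL\|f\|_B^2,\qquad\lambda\le\ell\le a_2.
\end{equation}
The annulus $\{a_2/2<|\xi-a|<a_2\}$ has area at least $c\eps^2/L$, and on it $|Z-Z(\infty)|\le Ch\|Z\|$. Averaging $Z=\tilde v-v^\perp$ over this annulus gives $|Z(\infty)|^2\le CLJ+Ch^2\|Z\|^2$. By Step 1, $|\int\omega Z\cdot Z_j\,d\xi|\le C\|v^\perp\|_B$. An element of $\cK$ is determined by these four integrals and its value at $\infty$, and on $\Sp^2$ these functionals do not depend on the parameters. Therefore $\|Z\|^2\le CLJ$, and so $\|\tilde v\|_B^2\le CLJ$.

Integrating \eqref{eq:circle} in $\ell$ now yields $\int_B\rho^{-2}|\tilde v|^2\,d\xi\le CL^3J$. In $\Omega\setminus B$ we have $\rho^{-2}\le CL\eps^{-2}$. Thus $M\le CL^3J$. Since $\eps L^3\to0$, \eqref{eq:J} gives $I-C\eps M\ge cL^{-3}M$.
\end{proof}

\begin{proposition}\label{pr:linear}
Let $p$ be large. For every field $f$ with $\|f\|_{**}<\infty$ there are a unique field $v$ satisfying \eqref{eq:orth} and unique numbers $c_1,\dots,c_4$ such that $\cJ v=f+\sum c_jF_j$. They satisfy
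\[
\|v\|_*+\sum|c_j|\le CL^3\|f\|_{**}.
\]
\end{proposition}

\begin{proof}
Let $\|f\|_{**}=1$. Lemma~\ref{la:coercive} and the Lax--Milgram lemma give a unique weak solution, with $\|v\|_H\le CL^3$. By averaging over the symmetry group, the equation also holds for test fields that are not equivariant. Since $v\cdot u_0=0$, it can be written as
\begin{equation}\label{eq:deltav}
\Delta v=f+\sum c_jF_j-|\nabla u_0|^2v-\big(2\nabla u_0\cdot\nabla v+\tau(u_0)\cdot v\big)u_0.
\end{equation}
Hence $v\in W^{2,q}(\Sp^{n-1})$ for all $q<\infty$, and $\|v\|_*$ is finite. Testing with the fields whose profiles are $\lambda^2\omega P_0Z_j$, and whose $H$-norms are bounded, gives $|c_j|\le CL^3$.

For $|\xi|\le5\eps$, \eqref{eq:reduced} and \eqref{eq:deltav} form a linear elliptic system in two variables. Its coefficients are bounded after rescaling a disc of radius $c\rho$ to unit size. Interior $W^{2,q}$ estimates on such discs give
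\[
[v]\le C\Big(\|v\|_H+1+\sum|c_j|\Big)\le CL^3\qquad\text{for }|\xi|\le4\eps.
\]

Let $\chi=1-\chi_0(\xi/(4\eps))$, extended as a $0$-homogeneous function. By the last estimate, \eqref{eq:deltav} and \eqref{eq:outer},
\[
\rho^2|\Delta(\chi v)|\le A:=CL^3+C\eps\|v\|_*.
\]
The map $\phi=(\chi v)^\flat$ is equivariant, so \eqref{eq:reduced} and \eqref{eq:outer} imply
\[
\tfrac12\Delta|\phi|^2\ge|\nabla\phi|^2-|\phi||\Delta\phi|\ge\rho^{-2}|\phi|\big(\tfrac1{10}|\phi|-A\big).
\]
The weak maximum principle on $\Sp^{n-1}$ gives $|\phi|\le10A$, and hence $|\chi v|\le CA$. We now apply \eqref{eq:grad2} with $\varrho=t+|x|^2/20$, $B=A\eps^{-2}$ and $\kappa=\eps$, and obtain $[\chi v]\le CA$. Thus $\|v\|_*\le CL^3+C\eps\|v\|_*$, and the last term can be absorbed.
\end{proof}

\begin{corollary}\label{co:reduction}
Let $p$ be large. For every $\sigma\in\Sigma$ there is a $0$-homogeneous equivariant map $u$ into $\Sp^2$, which belongs to $W^{2,q}(\Sp^{n-1})$ for all $q<\infty$ and depends continuously on $\sigma$ in $C^1(\Sp^{n-1})$, such that for some numbers $c_j$
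\begin{equation}\label{eq:projected}
P_0\tau(u)=\sum c_jF_j,\qquad|u-u_0|+\rho|\nabla(u-u_0)|\le C\eps^2L^4.
\end{equation}
\end{corollary}

\begin{proof}
For a small field $v$ put $m=\sqrt{1-|v|^2}$ and $u=mu_0+v$. Then $P_0\tau(u)=\tau(u_0)+\cJ v+\mathcal R(v)$, where
\[
\mathcal R(v)=(m-1)\tau(u_0)+2\nabla m\cdot\nabla u_0+(|\nabla u|^2-|\nabla u_0|^2)v.
\]
By Lemma~\ref{la:ansatz}, $\rho^2|\mathcal R(v)-\mathcal R(v')|\le C([v]+[v'])[v-v']$. Consequently
\[
\|\mathcal R(v)-\mathcal R(v')\|_{**}\le C(\|v\|_*+\|v'\|_*)\|v-v'\|_*.
\]
By Proposition~\ref{pr:linear}, \eqref{eq:errornorm} and the contraction principle, there is exactly one solution $v$ with \eqref{eq:orth} in a ball $\|v\|_*\le C\eps^2L^4$. For fixed $p$ and $N$ these solutions are bounded in $W^{2,q}(\Sp^{n-1})$. Continuity in $\sigma$ follows from compactness and uniqueness.
\end{proof}

\subsection{The balancing conditions}

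We identify complex numbers with vectors in the plane. Let
\[
Y_1=a_2,\qquad Y_2=ia_2,\qquad Y_3=\xi-a,\qquad X_j=\chi_0\Big(\frac{\xi-a}{a_2}\Big)Y_j.
\]
The vector fields $X_j$ are supported in $B=\{|\xi-a|<a_2\}$. For the map $u$ of Corollary~\ref{co:reduction} define
\[
\cP_j(\sigma)=2\int_B\tau(u)\cdot(X_j\cdot Du)\,d\mu,\qquad j=1,2,3.
\]

\begin{lemma}\label{la:balance}
The map $\cP\colon\Sigma\to\R^3$ is continuous, and
\begin{equation}\label{eq:balance}
\frac{\cP(\sigma)}{8\pi h^2}=\Big(-\alpha_1\alpha_2,\ \ \frac{\beta^2}{\alpha_2^2}-\frac{\alpha_2^2}{2},\ \ 2\beta^2-\frac{\beta^2}{\alpha_2^2}\Big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
We may replace $\tau(u)$ with $\Delta u$, use \eqref{eq:reduced} and integrate by parts. The result involves only $u$ and $Du$, so $\cP$ is continuous. By \eqref{eq:u0b} and \eqref{eq:projected},
\begin{equation}\label{eq:ub}
|u-b|+\rho|D(u-b)|\le Ch\ \text{ in }B,\qquad\int_B|D(u-b)|^2\,d\xi\le Ch^2L.
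\end{equation}
In particular $\int_B|Du|^2\,d\xi\le C$, and replacing $g^{ij}$ with $\delta_{ij}$ costs $O(1/N)=o(h^2)$. With the identity
\[
|Du|^2\dv X-2\,\partial_iu\cdot\partial_lu\;\partial_iX^l=-8\operatorname{Re}\big((u_\xi\cdot u_\xi)X_{\bar\xi}\big),
\]
where the dot product is complex bilinear, we arrive at
\begin{equation}\label{eq:pohozaev}
\begin{split}
\cP_j={}&-8\operatorname{Re}\int_B(u_\xi\cdot u_\xi)(X_j)_{\bar\xi}\,w\,d\xi+\int_B(X_j\cdot Dw)|Du|^2\,d\xi\\
&+\int_B\dv(wVX_j)|u^\flat|^2\,d\xi+o(h^2).
\end{split}
\end{equation}

\textsc{Step 1 (the interaction).}
The first integrand is supported in the annulus $\{a_2/2\le s\le a_2\}$, which has area $O(h^2)$. There $w=1+o(1)$, and $D(u-u_0)=o(1)$ by \eqref{eq:projected}. Since $h/\eps\to0$, we also have
\[
\zeta=o(1),\qquad\zeta_\xi=-\frac{\lambda}{(\xi-a)^2}+o(1),\qquad\zeta_{\bar\xi}=-\frac{\lambda}{(\bar\xi-a)^2}+o(1),
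\]
and the leading terms are bounded. Hence on the annulus
\[
u_\xi\cdot u_\xi=\frac{4\zeta_\xi\overline{\zeta_{\bar\xi}}}{(1+|\zeta|^2)^2}+o(1)=H+o(1),\qquad H(\xi):=\frac{4\lambda^2}{(\xi-a)^2(\xi-\bar a)^2}.
\]
By Stokes' theorem the first term of \eqref{eq:pohozaev} is $8\pi\operatorname{Re}\operatorname{Res}_a(HY_j)+o(h^2)$. For $j=1,2,3$ the residues are
\[
-i\lambda^2/a_2^2,\qquad\lambda^2/a_2^2,\qquad-\lambda^2/a_2^2.
\]

\textsc{Step 2 (the weight).}
We have $|X_j\cdot Dw|\le Ch^2$. The measure $|Db|^2d\xi$ has mass $8\pi$ and is concentrated at the scale $\lambda=o(h)$ around $a$. By \eqref{eq:ub}, the second term is $8\pi Y_j(a)\cdot Dw(a)+o(h^2)$. By \eqref{eq:weight}, up to $o(h^2)$ it equals
\[
-8\pi a_1a_2,\qquad-4\pi a_2^2,\qquad0.
\]

\textsc{Step 3 (the potential).}
Since $|b^\flat|=2\lambda s/(\lambda^2+s^2)$, we have $\int_B|b^\flat|^2\,d\xi=8\pi\lambda^2(\log(a_2/\lambda)+O(1))$. By \eqref{eq:ub}, $\|u-b\|_{L^2(B)}\le C\lambda$. Therefore
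\[
\eps^{-2}\int_B|u^\flat|^2\,d\xi=8\pi\eps^{-2}\lambda^2L\,(1+o(1))=8\pi\beta^2h^2+o(h^2),
\]
and the annulus of Step 1 contributes only $O(\eps^{-2}\lambda^2)=o(h^2)$ to this quantity. Moreover $\dv(wVX_j)=\eps^{-2}(\dv X_j+O(h))$, where $\dv X_j$ is bounded and equals $\dv Y_j$ for $s\le a_2/2$. Up to $o(h^2)$, the third term is therefore
\[
0,\qquad0,\qquad16\pi\beta^2h^2.
\]
Adding the three contributions gives \eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cones}]
The leading term in \eqref{eq:balance} has exactly one zero in $\Sigma$, namely $(0,1/\sqrt2,1/\sqrt8)$. This zero is interior and nondegenerate. By the homotopy invariance of the Brouwer degree, for large $p$ and every $N\ge p^4$ there is $\sigma\in\Sigma$ with $\cP(\sigma)=0$. We claim that the corresponding map $u$ is harmonic.

The vector $\tau(u)$ is orthogonal to $u$, and $P_0$ is injective on $u^\perp$. So by \eqref{eq:projected} and \eqref{eq:ub}, for $\xi_2>0$,
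\[
w\,\tau(u)=\omega\sum c_j\tilde Z_j,\qquad\tilde Z_j=Z_j+O(h).
\]
Let $T_1,\dots,T_4$ be defined like $Z_1,\dots,Z_4$, with $u$ in place of $b$. On the support of $\omega$ we have $T_i=Z_i+O(h)$ and $X_j=Y_j$. Hence $\cP(\sigma)=0$ means that $\int_B\tau(u)\cdot T_i\,d\mu=0$ for $i=1,2,3$. The same holds for $i=4$, because $\tau(u)\cdot(e_3\times u)$ is a divergence on $\Sp^{n-1}$ and is even in $x_3$. Thus
\[
\sum_j\Big(\int\omega\,Z_i\cdot Z_j\,d\xi+O(h)\Big)c_j=0,\qquad i=1,\dots,4.
\]
The Gram matrix here is positive definite and independent of all parameters. So all $c_j$ vanish and $\tau(u)=0$. By elliptic regularity $u$ is smooth away from the origin, and by \eqref{eq:ub} it is not constant.

Now fix $p$, and let $N_0=p^4$ and $\Phi_N=u$. By \eqref{eq:u0} and \eqref{eq:projected},
\[
|\nabla\Phi_N|\le C/\rho\le Ch^{-2}(t+|x|^2)^{-1/2}.
\]
Since $h$ does not depend on $N$, this is \eqref{eq:conebound}.
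\end{proof}

\section{Removing the singularity}\label{s:smooth}

In this section $\Phi=\Phi_N$ are the maps of Theorem~\ref{th:cones}, $N$ is large, and constants may depend on $\Lambda$. We use only the properties listed in that theorem.

\begin{theorem}[Smoothing]\label{th:smoothing}
For all sufficiently large $N$ there is a harmonic map $u\in C^\infty(\R^n,\Sp^2)$ such that
\begin{equation}\label{eq:smoothing}
|\nabla u|^2\le\frac{2\Lambda}{1+t}\ \text{ in }\R^n,\qquad|u-\Phi|+\sqrt t\,|\nabla(u-\Phi)|\le Ct^{-1/4}\ \text{ for }t\ge1.
\end{equation}
\end{theorem}

As $N\to\infty$, the harmonic map equation turns into the harmonic map heat flow with time $-t$, which is invariant under shifts of $t$. Accordingly, we look for $u$ near the smooth map
\[
\Psi(x,t)=\Phi(x,t+1).
\]

\subsection{Derivative bounds}

\begin{lemma}\label{la:derivatives}
We have
\[
|\nabla\partial_x^\alpha\Phi|\le Ct^{-\frac{|\alpha|+1}{2}}\quad(|\alpha|\le3),\qquad|\partial_x^\alpha\Phi_t|\le Ct^{-1-\frac{|\alpha|}{2}}\quad(|\alpha|\le2),\qquad|\Phi_{tt}|\le Ct^{-2}.
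\]
\end{lemma}

\begin{proof}
By homogeneity and smoothness, these bounds hold with finite constants for each $N$. Let $M_j$ be the best constant in the first one for $|\alpha|=j$. Then $M_0\le\sqrt\Lambda$. If $M_0,\dots,M_{j-1}\le C$, then for $|\alpha|=j$ we have $|\partial_x^\alpha\Phi|\le Ct^{-j/2}$, and differentiating the equation gives $|\Delta\partial_x^\alpha\Phi|\le C(1+M_j)t^{-j/2-1}$. By \eqref{eq:grad2}, $M_j\le C/\kappa+C\kappa(1+M_j)$. A small $\kappa$ yields $M_j\le C$.

The second bound follows by applying \eqref{eq:average} to the $x$-derivatives of
\[
g:=\Delta_y\Phi=-\Delta_x\Phi-\Big(|\nabla_x\Phi|^2+\frac{2t}{N}|\Phi_t|^2\Big)\Phi.
\]
The first two bounds give $|g_t|\le Ct^{-2}+\frac CN|\Phi_{tt}|$. Differentiating \eqref{eq:average} in $t$, we get $\sup t^2|\Phi_{tt}|\le C+\frac CN\sup t^2|\Phi_{tt}|$, which proves the third.
\end{proof}

By \eqref{eq:laplace}, $\tau(\Psi)(x,t)=-\frac2N(\Phi_{tt}+|\Phi_t|^2\Phi)(x,t+1)$. Lemma~\ref{la:derivatives} therefore implies
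\begin{gather}
|\nabla\Psi|^2\le\frac{\Lambda}{1+t},\qquad|\tau(\Psi)|\le\frac{C}{N(1+t)^2},\label{eq:Psi1}\\
|\Psi-\Phi|+\sqrt t\,|\nabla(\Psi-\Phi)|\le\frac Ct\qquad\text{for }t\ge1.\label{eq:Psi2}
\end{gather}

\subsection{The linearization at the homogeneous map}

It is convenient to drop the constraint $|u|=1$. For maps into $\R^3\setminus\{0\}$ let
\[
\cT(u)=\Delta u+\Gamma(u),\qquad\Gamma(u)=|\nabla u|^2\frac{u}{|u|^2}.
\]
This agrees with $\tau(u)$ for maps into $\Sp^2$. If $\cT(u)=0$, then $|u|^2$ is harmonic, which will allow us to recover the constraint. The linearization of $\cT$ at $\Phi$ is
\[
\cL\psi=\Delta\psi+\cB\psi,\qquad\cB\psi=|\nabla\Phi|^2\big(\psi-2(\psi\cdot\Phi)\Phi\big)+2(\nabla\Phi\cdot\nabla\psi)\Phi.
\]
For maps on $\{t>0\}$ we use the norms
\[
\|\psi\|_\delta=\sup t^\delta\big(|\psi|+\sqrt t\,|\nabla\psi|\big),\qquad\|f\|'_\delta=\sup t^{\delta+1}|f|.
\]

Let $R=|(x,y)|$. For fixed $N$, the operator $R^2\cL$ is a translation invariant elliptic system on the cylinder $\R\times\Sp^{n-1}$, with $\log R$ as the first coordinate. Such an operator is an isomorphism between exponentially weighted Sobolev spaces for all weights outside a discrete set, see \cite[Section 1]{LM85}. We use the following consequence.
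\begin{itemize}
\item[(S)] There is a discrete set $\mathcal D_N\subset\R$ such that for $\delta\notin\mathcal D_N$ and $f\in C_c^\infty(\R^n\setminus\{0\})$ the equation $\cL\psi=f$ has a solution with $\sup R^{2\delta}(|\psi|+R|\nabla\psi|)<\infty$.
\end{itemize}
After averaging over rotations of $y$, this solution depends only on $(x,t)$. It satisfies $\|\psi\|_\delta<\infty$ if $\delta>0$. What we need is a bound independent of $N$.

\begin{proposition}\label{pr:cone}
Every sequence $N\to\infty$ has a subsequence for which there are $\delta\in(\frac14,\frac12)$ and $C_*$ with the following property. For every $N$ in the subsequence and every $f$ with $\|f\|'_\delta<\infty$, the equation $\cL\psi=f$ has exactly one solution in $\{t>0\}$ with $\|\psi\|_\delta<\infty$, and $\|\psi\|_\delta\le C_*\|f\|'_\delta$.
\end{proposition}

\begin{proof}
\textsc{Step 1 (choice of $\delta$).}
By Lemma~\ref{la:derivatives}, along a subsequence $\Phi_N\to W$ and $\nabla_x\Phi_N\to\nabla_xW$, locally uniformly in $(x,t)\in\R^3\times(0,\infty)$. The limit is a smooth solution of
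\[
W_t+\Delta_xW+|\nabla_xW|^2W=0
\]
of the form $W(x,t)=W_1(x/\sqrt t)$, with $\nabla_xW_1$ bounded. In the terminology of \cite{LW99}, $W_1$ is a quasi-harmonic sphere. Let $\mathcal A$ be the self-adjoint operator associated with the form
\[
\int_{\R^3}\big(|\nabla_x\phi|^2-|\nabla_xW_1|^2|\phi|^2\big)e^{-|x|^2/4}\,dx
\]
on the space of $\phi\in L^2(e^{-|x|^2/4}dx)$ with $\phi\perp W_1$ pointwise. The Gaussian Sobolev space embeds compactly into $L^2(e^{-|x|^2/4}dx)$, so $\mathcal A$ has an orthonormal basis of eigenfields, with eigenvalues $\mu_1,\mu_2,\dots$. Choose $\delta\in(\frac14,\frac12)$ outside the countable set $\{-\mu_j\}_j\cup\bigcup_N\mathcal D_N$.

We claim that $\|\psi\|_\delta\le C_*\|\cL\psi\|'_\delta$ whenever $\|\psi\|_\delta<\infty$ and $N$ is a large member of the subsequence. Suppose not. Then along a further subsequence there are $\psi_N$ with $\|\psi_N\|_\delta=1$ and $\|\cL\psi_N\|'_\delta\to0$.

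\textsc{Step 2 (localization).}
By \eqref{eq:conebound},
\[
t|\cB\psi_N|\le C\Big(\frac{t}{t+|x|^2}\Big)^{1/2}\big(|\psi_N|+\sqrt t\,|\nabla\psi_N|\big).
\]
In particular $\|\Delta\psi_N\|'_\delta\le C$. Lemma~\ref{la:poisson} gives $1\le C\|\Delta\psi_N\|'_\delta$, and so $\|\cB\psi_N\|'_\delta\ge c$ for large $N$. The problem and the norms are invariant under the scalings $\psi\mapsto\ell^{2\delta}\psi(\ell x,\ell^2t)$. After such a scaling we find $x_N$ with
\begin{equation}\label{eq:nontrivial}
|x_N|\le C,\qquad\big(|\psi_N|+|\nabla\psi_N|\big)(x_N,1)\ge c.
\end{equation}

\textsc{Step 3 (the parabolic limit).}
Let $\psi_N^\eta$ be the mollification of $\psi_N$ in $x$ at scale $\eta$. Then
\[
|\psi_N^\eta-\psi_N|\le\eta\,t^{-\delta-1/2},\qquad|\Delta_y\psi_N^\eta|\le Ct^{-\delta-1}+C\eta^{-1}t^{-\delta-1/2}.
\]
By \eqref{eq:average}, the second bound also holds for $\partial_t\psi_N^\eta$. Hence the $\psi_N$ are locally equicontinuous in $\R^3\times(0,\infty)$. We may assume that $\psi_N\to\psi$ locally uniformly and $\nabla_x\psi_N\rightharpoonup\nabla_x\psi$ locally weakly-$*$ in $L^\infty$. Locally $|\partial_t\psi_N|\le C\sqrt N$, so that $\frac{2t}{N}\partial_t\Phi_N\cdot\partial_t\psi_N\to0$. In the limit we obtain
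\[
\psi_t+\Delta_x\psi+|\nabla_xW|^2\big(\psi-2(\psi\cdot W)W\big)+2(\nabla_xW\cdot\nabla_x\psi)W=0,
\]
with $|\psi|+\sqrt t\,|\nabla_x\psi|\le t^{-\delta}$.

The function $g=\psi\cdot W$ solves $g_t+\Delta_xg=0$. By the maximum principle, $|g(x,t)|\le\sup|g(\cdot,T)|\le T^{-\delta}$ for all $T>t$. Thus $\psi\perp W$, and $\phi(x,s)=\psi(e^{s/2}x,e^s)$ solves $\phi_s=\mathcal A\phi$. The coefficient of $\phi$ along the $j$-th eigenfield is a multiple of $e^{\mu_js}$, and it is bounded by $Ce^{-\delta s}$ for all $s\in\R$. Since $\mu_j\ne-\delta$, it vanishes. Hence $\psi=0$.

\textsc{Step 4 (the contradiction).}
Fix $s>0$, and consider the heat kernel of $\R^n$ at time $s$, centered at a point with $(x,t)=(x_N,1)$. With respect to this probability measure, $x$ has bounded mean and variance, while $t$ has mean $1+s$ and variance $(4s+2s^2)/N$. We know that $\psi_N\to0$ locally uniformly, and that $e^{s\Delta}|\psi_N|^4\le e^{s\Delta}t^{-4\delta}\le1$ at the center. It follows that $(e^{s\Delta}|\psi_N|^2)(x_N,1)\to0$. By \eqref{eq:grad1},
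\[
\limsup_{N\to\infty}|\nabla\psi_N|(x_N,1)\le C\sqrt s.
\]
As $s$ is arbitrary, this contradicts \eqref{eq:nontrivial} and proves the claim.

\textsc{Step 5 (solvability).}
The claim gives uniqueness, and together with (S) it proves the proposition for $f\in C_c^\infty(\{t>0\})$. A general $f$ is an almost everywhere limit of such maps $f_i$ with $\limsup\|f_i\|'_\delta\le\|f\|'_\delta$. For fixed $N$, interior elliptic estimates allow us to pass to the limit.
\end{proof}

\subsection{Correcting the shifted map}

\begin{proof}[Proof of Theorem~\ref{th:smoothing}]
It suffices to show that every sequence $N\to\infty$ contains values for which the conclusion holds, with $C$ in \eqref{eq:smoothing} depending only on $\Lambda$. We pass to the subsequence of Proposition~\ref{pr:cone}. In Steps 1 and 2, constants may also depend on $C_*$.

We will use that the first and second derivatives of $(u,P)\mapsto|P|^2u/|u|^2$ are bounded for $\frac12\le|u|\le2$ and $|P|\le C$, with bounds that do not depend on the size of the matrix $P$.

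\textsc{Step 1 (large $t$).}
Let $T\ge2$, and let $\chi(t)\in[0,1]$ be a smooth function that vanishes for $t\le T/2$ and equals $1$ for $t\ge T$. Consider the equation
\begin{equation}\label{eq:outerproblem}
\cL\psi=-\chi\big(\cT(\Psi)+\mathcal E(\psi)\big),\qquad\mathcal E(\psi):=\Gamma(\Psi+\psi)-\Gamma(\Psi)-\cB\psi.
\end{equation}
By \eqref{eq:Psi1}, $\|\chi\cT(\Psi)\|'_\delta\le C/N$. Since $\cB$ is the derivative of $\Gamma$ at $\Phi$, \eqref{eq:Psi2} shows that for small $\psi$, $\psi'$
\[
\|\chi(\mathcal E(\psi)-\mathcal E(\psi'))\|'_\delta\le C\big(T^{-1}+\|\psi\|_\delta+\|\psi'\|_\delta\big)\|\psi-\psi'\|_\delta.
\]
Fix $T$ large, independently of $N$. By Proposition~\ref{pr:cone} and the contraction principle, for large $N$ equation \eqref{eq:outerproblem} has a solution with $\|\psi\|_\delta+\|\Delta\psi\|'_\delta\le C/N$.

The map $u_1=\Psi+\chi\psi$ belongs to $W^{2,q}_{loc}(\R^n)$ for all $q<\infty$. It satisfies
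\begin{equation}\label{eq:u1}
\cT(u_1)=0\quad\text{for }t\ge T,\qquad|\cT(u_1)|\le C/N\quad\text{for }t\le T.
\end{equation}

\textsc{Step 2 (bounded $t$).}
The remaining error vanishes for large $t$, so we can use a rapidly decaying weight. For $\gamma\ge1$ let
\[
|\phi|_\gamma=\sup\,(1+t)^\gamma\big(|\phi|+\sqrt{1+t}\,|\nabla\phi|\big),\qquad|f|'_\gamma=\sup\,(1+t)^{\gamma+1}|f|.
\]
If $N\ge8\gamma+12$, Lemma~\ref{la:poisson} with $\kappa=\gamma^{-1/2}$ provides an inverse of the Laplacian with $|\Delta^{-1}f|_\gamma\le5\gamma^{-1/2}|f|'_\gamma$. For large $N$ and $|\phi|_\gamma,|\phi'|_\gamma\le\frac14$ we have
\[
|\Gamma(u_1+\phi)-\Gamma(u_1+\phi')|'_\gamma\le C_1|\phi-\phi'|_\gamma,
\]
where $C_1\ge1$ depends on $\Lambda$ but not on $\gamma$. Fix $\gamma=100C_1^2$. Then
\[
\phi\longmapsto-\Delta^{-1}\big(\cT(u_1)+\Gamma(u_1+\phi)-\Gamma(u_1)\big)
\]
has Lipschitz constant at most $\frac12$ on the ball $|\phi|_\gamma\le\frac14$. By \eqref{eq:u1}, $|\cT(u_1)|'_\gamma\le C(1+T)^{\gamma+1}/N$. So for large $N$ there is a fixed point $\phi$ with $|\phi|_\gamma=O(1/N)$.

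\textsc{Step 3 (conclusion).}
The map $u=u_1+\phi$ solves $\cT(u)=0$ in $\R^n$, and it is smooth by elliptic regularity. The function $|u|^2$ is harmonic and bounded, hence constant. It tends to $1$ as $t\to\infty$. Thus $u$ is a harmonic map into $\Sp^2$. Finally,
\[
|u-\Psi|+\sqrt{1+t}\,|\nabla(u-\Psi)|\le O(1/N)\,(1+t)^{-1/4},
\]
so for large $N$ \eqref{eq:smoothing} follows from \eqref{eq:Psi1} and \eqref{eq:Psi2}.
\end{proof}

\section{Smooth entire minimizers and unstable singularities}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $N=n-3$ be so large that Theorems~\ref{th:cones} and~\ref{th:smoothing} apply and $16N\Lambda<(N-2)^2$. Let $\Phi$ and $u$ be the maps they provide. The map $\Phi$ belongs to $W^{1,2}_{loc}(\R^n)$, and it is weakly harmonic in all of $\R^n$ because a point has zero capacity. It is homogeneous and nonconstant, so $\sing\Phi=\{0\}$. By \eqref{eq:conebound}, \eqref{eq:smoothing} and Lemma~\ref{la:hardy}, both $\Phi$ and $u$ are unique minimizers on every bounded domain, also as maps into $\Sp^k$ for any $k\ge2$.

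Let $u_R=u(R\,\cdot)$. By \eqref{eq:smoothing}, $u_R\to\Phi$ and $\nabla u_R\to\nabla\Phi$ pointwise in $\{t>0\}$, and $|\nabla u_R|^2\le2\Lambda/t\in L^1_{loc}(\R^n)$. By dominated convergence $u_R\to\Phi$ in $W^{1,2}_{loc}(\R^n)$. In particular $u$ is not constant. By the $\eps$-regularity theorem of Schoen and Uhlenbeck \cite{SU82}, a strongly convergent sequence of minimizers converges smoothly near every regular point of its limit. Hence $u_R\to\Phi$ in $C^\infty_{loc}(\R^n\setminus\{0\})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
Let $u_j=u(j\,\cdot)$, and let $\varphi_j$ and $\varphi$ be the restrictions of $u_j$ and $\Phi$ to $\Sp^{n-1}$. Since $u$ is not constant, $\sup_{B_{1/2}}|\nabla u_j|=j\sup_{B_{j/2}}|\nabla u|\to\infty$. The other assertions are contained in Theorem~\ref{th:main}.
\end{proof}

\end{document}
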